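\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}[section]
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sym}{sym}

\title{Instance optimality of the adaptive Morley element method}
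\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the adaptive Morley element method for the fourth order elliptic problem is instance optimal in every space dimension. The result holds for bulk marking with any parameter $\theta\in(0,1)$ and for the classical maximum marking with any parameter. One bisection per marked element suffices, and there is no coarsening. The proof combines a counting argument for the bisections of a competing mesh with a concentration property and a weak-type maximal inequality for the error indicators.
\end{abstract}
\maketitle

\section{Introduction}
We study the meshes produced by the adaptive Morley element method. An adaptive method is \emph{rate optimal} if it attains every algebraic rate that the best meshes attain. For conforming elements and second order problems, this is known for D\"orfler's bulk marking \cite{Do} with a small parameter $\theta$; see \cite{St07,CKNS,CFPP}. Hu, Shi and Xu \cite{HSX} proved convergence and rate optimality for the Morley element, again for small $\theta$. Their analysis was developed further in \cite{CGH,Ga} and, in three dimensions, in \cite{CP}.

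Two recent papers concern conforming elements for the Poisson problem. Diening and Storn \cite{DS} prove rate optimality for all $\theta<1$, which does not follow from the usual axioms \cite{DK}. Li \cite{Li} proves rate optimality of the maximum marking of \cite{BR} if the refinement creates a node inside each face of a marked element. With one bisection per marked element, his estimate loses a logarithmic factor.

\emph{Instance optimality} is a stronger property, and it involves no approximation class. It requires a constant $C$ such that every computed mesh $\cT_k$ and every competing mesh $\cT$ satisfy
\begin{equation}\label{intro}
C(\#\cT-\#\cT_0)\le\#\cT_k-\#\cT_0\quad\Longrightarrow\quad\err(\cT_k)\le C\err(\cT),
\end{equation}
where $\err$ is the total error. This is known for a method with coarsening \cite{BDD}. It is also known in two dimensions for a modified maximum marking that accumulates indicators over refinement closures, both for conforming elements \cite{DKS,IP} and for the nonconforming linear element \cite{KS}. To our knowledge it has not been proved for bulk marking, for the unmodified maximum marking, or for any method without coarsening in dimension $d\ge3$.

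We prove \eqref{intro} for the Morley element in every dimension $d\ge2$ (Theorem~\ref{main}). The theorem covers the algorithm of \cite{HSX} for all $\theta\in(0,1)$, and it fails for $\theta=1$. It also covers maximum marking with one bisection per marked element.

There are three difficulties. First, the classical proof charges the whole competing mesh at every step, and the resulting sum is controlled only for algebraic rates. We charge only those bisections of the competitor that the algorithm itself performs shortly afterwards. Second, large $\theta$ requires the estimator to concentrate on few elements. This property was introduced in \cite{DS}, and we prove a version of it for the Morley element. Third, under maximum marking an indicator may be large only temporarily, while one bisection need not reduce the error. We count such elements by a weak-type maximal inequality which has no logarithmic factor.

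Section 2 introduces the method. Section 3 proves an exact form of quasi-orthogonality. Concentration and the maximal inequality are established in Sections 4 and 5, and the main theorem in Section 6. Section 7 extends the result to arbitrary shape-regular competitors, to the nonconforming linear element and, for bulk marking, to conforming elements. Section 8 contains some comments.

\section{The Morley element and the adaptive algorithm}
Let $\Om\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. Let $\cC$ be a symmetric positive definite linear map on the space $\mathbb S$ of symmetric $d\times d$ matrices; this includes the Kirchhoff plate. We equip $H:=L^2(\Om;\mathbb S)$ with the product $\ip\sigma\tau:=\int_\Om\cC\sigma:\tau$ and its norm $\|\cdot\|$. The norm over $B\cap\Om$ is $\|\cdot\|_B$. Given $0\ne f\in L^2(\Om)$, let $u\in W:=H^2_0(\Om)$ solve
\begin{equation}\label{cont}
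\ip{\na^2u}{\na^2w}=(f,w)\quad\text{for all }w\in W,
\end{equation}
and put $\sigma:=\na^2u$.

Let $\cT_0$ be a conforming simplicial mesh satisfying the matching condition of \cite{St08}. Newest vertex bisection generates a forest $\F$ of simplices with roots $\cT_0$. A simplex $K$ of generation $n$ has size $h_K:=|K|^{1/d}\approx2^{-n/d}$. Let $\T$ be the set of conforming refinements of $\cT_0$. For $\cT\in\T$, let $\cA(\cT)\subset\F$ be the set of proper ancestors of its elements, so that $\#\cA(\cT)=\#\cT-\#\cT_0$. Constants hidden in $\lesssim$ and $\approx$ depend only on $\cT_0$, $\cC$ and the marking parameters.

We recall some standard facts \cite{BDD,St08}. Uniform refinements are conforming. Up to translations and dyadic dilations, only finitely many simplices and vertex patches occur. Shape regularity gives
\begin{equation}\label{lip}
h_K\lesssim h_{K'}+\dist(K,K')\quad\text{for }K,K'\in\cT\in\T.
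\end{equation}
If $\cT_{j+1}$ is the smallest conforming refinement of $\cT_j$ in which all elements of $\cM_j\subset\cT_j$ are bisected, then
\begin{equation}\label{closure}
\#\cT_k-\#\cT_0\lesssim\sum_{j<k}\#\cM_j.
\end{equation}

A face $F$ has diameter $h_F$, barycenter $x_F$ and unit normal $\nu$, and $\omega_F$ is the union of the adjacent elements. The jump across $F$ is $[\cdot]$, which means the trace if $F\subset\partial\Om$. For tensors we set $[\tau]_t:=[\tau](I-\nu\otimes\nu)$.

The degrees of freedom of the Morley element \cite{WX} are the means of $v$ over the $(d-2)$-dimensional subsimplices (vertex values if $d=2$) and the means of $\partial_\nu v$ over the faces. The space $W_\cT$ consists of the piecewise quadratics whose degrees of freedom are single-valued and vanish on $\partial\Om$. The degrees of freedom define interpolations $I_K$ on $H^2(K)$ and $I_\cT:W\to W_\cT$. By the divergence theorem they determine $\int_F\na v$ on each face. Hence $\int_F[\na v]=0$ for $v\in W_\cT$, and
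\begin{equation}\label{commute}
\na^2_\cT I_\cT w=\Pi_\cT\na^2w.
\end{equation}
Here $\na_\cT$ acts elementwise and $\Pi_\cT$ is the orthogonal projection of $H$ onto the piecewise constants. The discrete solution $u_\cT\in W_\cT$ and $\sigma_\cT:=\na_\cT^2u_\cT$ are given by
\begin{equation}\label{disc}
\ip{\sigma_\cT}{\na^2_\cT v}=(f,v)\quad\text{for all }v\in W_\cT.
\end{equation}
As in \cite{HS,HSX}, the indicators and the oscillation are
\begin{gather*}
\eta_K:=h_K^2\|f\|_{L^2(K)}+\Big(\sum_{F\subset\partial K}h_K\|[\sigma_\cT]_t\|_{L^2(F)}^2\Big)^{1/2},\\
\osc^2(f,\cT):=\sum_{K\in\cT}h_K^4\|f-f_K\|^2_{L^2(K)},
\end{gather*}
where $f_K$ is the mean of $f$ over $K$. For $\cR\subset\cT$ we put $\eta_\cT^2(\cR):=\sum_{K\in\cR}\eta_K^2$, and $\eta_\cT:=\eta_\cT(\cT)$. A subscript $j$ always stands for $\cT_j$.

\begin{algorithm}\label{alg}
For $j=0,1,2,\dots$, solve \eqref{disc} on $\cT_j$, compute the indicators, choose $\cM_j\subset\cT_j$, and let $\cT_{j+1}$ be the smallest conforming refinement in which all elements of $\cM_j$ are bisected. One of the following rules is used throughout.
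\begin{itemize}
\item[(D)] Given $\theta\in(0,1)$, the set $\cM_j$ satisfies $\eta_j^2(\cM_j)\ge\theta\eta_j^2$ and has minimal cardinality up to a fixed factor.
\item[(M)] Given $\mu\in(0,1]$ and $\theta_*\in(0,1)$, the set $\cM_j$ is nonempty and
\[
\eta_j^2(\{K'\in\cT_j:\mu\eta_{K'}>\eta_K\})\le\theta_*\eta_j^2\quad\text{for each }K\in\cM_j.
\]
\end{itemize}
\end{algorithm}
Rule (D) gives the algorithm of \cite{HSX}. Rule (M) admits the maximum marking $\cM_j=\{K:\eta_K\ge\mu\max_{K'}\eta_{K'}\}$ and any nonempty subset of it. With $\mu=1$, it also admits bulk marking by sorting for every $\theta\le\theta_*$.

We need a local right inverse of $I_\cT$. For $d=2,3$ such operators are known \cite{Ga,VZ,CP}. The following construction works for all $d$.

\begin{lemma}\label{comp}
For $v\in W_\cT$ there is $w\in W$ with $I_\cT w=v$ and
\[
\|\na^2(w-v)\|_K^2\lesssim\sum_{F\cap K\ne\emptyset}h_F\|[\na^2_\cT v]_t\|_{L^2(F)}^2\quad\text{for all }K\in\cT.
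\]
In particular, $\|\na^2w\|_K$ is bounded by a multiple of the norm of $\na^2_\cT v$ over the elements touching $K$.
\end{lemma}
\begin{proof}
Let $z$ be a vertex with patch $\omega_z$ of size $h_z$. Let $Z_z$ be the space of piecewise quadratics on $\omega_z$ whose value and gradient have no jump on any face containing $z$. If $[\na^2_\cT v]_t=0$ on a face $F$, then $[\na v]$ is constant with mean zero, so it vanishes. Then $[v]$ is constant with mean zero on a subsimplex, so it vanishes too. Since there are finitely many patch shapes, some $w_z\in Z_z$ satisfies
\[
\sum_{i=0}^2h_z^{2i-4}\|\na_\cT^i(v-w_z)\|_{L^2(\omega_z)}^2\lesssim\sum_{F\ni z}h_F\|[\na^2_\cT v]_t\|_{L^2(F)}^2.
\]
Take a smooth partition of unity $(\chi_z)$ on $\overline\Om$, subordinate to the open vertex stars, with $|\na^i\chi_z|\lesssim h_z^{-i}$. Then $w_0:=\sum_z\chi_zw_z$ lies in $W$. The scaled $H^2(K)$ norm of $v-w_0=\sum_z\chi_z(v-w_z)$ obeys the asserted bound.

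We now correct the degrees of freedom. First add a multiple of a smooth bump at the barycenter of each interior $(d-2)$-subsimplex, to match the mean of $v$ there. Then add a multiple of $(x-x_F)\cdot\nu$ times a bump at $x_F$ for each interior face $F$, to match the mean of $\partial_\nu v$. The radii are small fixed multiples of the local mesh size, so no correction changes a value matched earlier. By the trace inequality, the corrections on $K$ are bounded by the scaled $H^2(K)$ norm of $v-w_0$.
\end{proof}

Next we express the jumps by test tensors. For each face $F$ of a simplex in $\F$, let $\beta_F\ge0$ be a scaled copy of a fixed smooth radial bump, centered at $x_F$ with radius $ch_F$. For small $c$, its support in $\overline\Om$ lies in $\omega_F$ and meets no other face, in every mesh that has $F$ as a face. Let $\gamma=(F,\mathbf a,\mathbf t)$, where $\mathbf a$ is a coordinate vector and $\mathbf t$ belongs to an orthonormal basis of the tangent space of $F$. Define on $\Om$
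\[
b_\gamma:=h_F^{1-d/2}\,\cC^{-1}\sym\big(\mathbf a\otimes(\nu\,\partial_{\mathbf t}\beta_F-\mathbf t\,\partial_\nu\beta_F)\big).
\]
The vector field in the inner parentheses is divergence free. Hence $\ip{\na^2w}{b_\gamma}=0$ for all $w\in W$. If $\tau$ is piecewise constant on a mesh with face $F$, then $\ip\tau{b_\gamma}=\pm h_F^{1-d/2}(\mathbf a\cdot[\tau]\mathbf t)\int_F\beta_F$. Therefore
\begin{equation}\label{ind}
\eta_K\approx h_K^2\|f\|_{L^2(K)}+\sum_{\gamma:\,F\subset\partial K}|\ip{\sigma-\sigma_\cT}{b_\gamma}|,
\end{equation}
where $F$ runs through the faces of $K$.

\section{Quasi-orthogonality}
For $K\in\F$ with children $K_1,K_2$, let $\Delta_K$ be the orthogonal projection of $H$ onto the tensors that are constant on $K_1$ and on $K_2$, vanish outside $K$, and have mean zero. These Haar projections are mutually orthogonal, and
\[
\Pi_\cT=\Pi_{\cT_0}+\sum_{K\in\cA(\cT)}\Delta_K.
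\]
For an arbitrary set $\Lambda\subset\F$ we define
\[
E(\Lambda)^2:=\sum_{K\in\F\setminus\Lambda}\delta_K,\qquad\delta_K:=\|\Delta_K\sigma\|^2+h_K^4\|f\|^2_{L^2(K)},
\]
and we write $E(\cT):=E(\cA(\cT))$. This quantity is positive and decreases under refinement. Summing a geometric series gives
\begin{equation}\label{ET}
E(\cT)^2=\|\sigma-\Pi_\cT\sigma\|^2+(1-2^{-4/d})^{-1}\sum_{K\in\cT}h_K^4\|f\|^2_{L^2(K)}.
\end{equation}

The next lemma represents the load on all meshes by one tensor field. It puts \eqref{disc} in the form of the Helmholtz-type schemes of \cite{Sch}.

\begin{lemma}\label{load}
There is $\rho\in H$ with $\|\Delta_K\rho\|\lesssim h_K^2\|f\|_{L^2(K)}$ for all $K\in\F$, such that
\[
(f,w)=\ip\rho{\na^2w}\quad\text{and}\quad(f,I_\cT w)=\ip\rho{\Pi_\cT\na^2w}\quad\text{for all }w\in W,\ \cT\in\T.
\]
\end{lemma}
\begin{proof}
Let $\Theta_Kw$ equal $I_{K_i}w-I_Kw$ on the child $K_i$ and zero outside $K$. Its piecewise Hessian is $\Delta_K\na^2w$. Suppose this vanishes. Then $\Theta_Kw$ is piecewise affine with matching degrees of freedom on $K_1\cap K_2$, so it is affine on $K$. Each degree of freedom of $K$ is an average of those of the children, and hence vanishes on $\Theta_Kw$. Thus $\Theta_Kw=0$.

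By finite dimensionality and scaling, $\|\Theta_Kw\|_{L^2(K)}\lesssim h_K^2\|\Delta_K\na^2w\|$. So there is $\rho_K$ in the range of $\Delta_K$ with
\[
(f,\Theta_Kw)=\ip{\rho_K}{\na^2w},\qquad\|\rho_K\|\lesssim h_K^2\|f\|_{L^2(K)}.
\]
Put $\rho:=\sigma_{\cT_0}+\sum_K\rho_K$, a convergent orthogonal series. The second identity follows from $I_\cT w=I_{\cT_0}w+\sum_{K\in\cA(\cT)}\Theta_Kw$, \eqref{commute} and \eqref{disc}. The first is its limit under uniform refinement.
\end{proof}

Let $X:=\na^2W$ and $Y:=X^\perp$. By \eqref{commute} and Lemma~\ref{comp}, $X_\cT:=\na^2_\cT W_\cT$ equals $\Pi_\cT X$. Its orthogonal complement among the piecewise constants is therefore $Y_\cT:=Y\cap\Pi_\cT H$. The spaces $Y_\cT$ increase under refinement. Let $Q$ and $Q_\cT$ be the orthogonal projections onto $Y$ and $Y_\cT$. Lemma~\ref{load} says that $\sigma=\rho-Q\rho$ and $\sigma_\cT=\Pi_\cT\rho-Q_\cT\rho$. Hence
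\begin{equation}\label{split}
\sigma-\sigma_\cT=(I-\Pi_\cT)\rho-(Q-Q_\cT)\rho.
\end{equation}

For $e\in X_\cT$, Lemma~\ref{comp} provides $\tau\in X$ with $\Pi_\cT\tau=e$ and $\|\tau\|\lesssim\|e\|$. Since $\|e\|^2=\ip e\tau$, we obtain
\begin{equation}\label{angle}
\|e\|\lesssim\|(I-Q)e\|\quad\text{for all }e\in X_\cT.
\end{equation}
Finally, we set
\begin{equation}\label{eT}
e_\cT:=\Pi_\cT\sigma-\sigma_\cT\in X_\cT,\qquad\xi_\cT:=(I-\Pi_\cT)(\rho-\sigma).
\end{equation}
Then $e_\cT-\xi_\cT=(Q_\cT-Q)\rho$ lies in $Y$.

\begin{lemma}\label{equiv}
For all $\cT\in\T$,
\[
E(\cT)^2\approx\|\sigma-\Pi_\cT\sigma\|^2+\osc^2(f,\cT)\approx\|\sigma-\sigma_\cT\|^2+\osc^2(f,\cT)\approx\eta_\cT^2.
\]
\end{lemma}
\begin{proof}
We bound each quantity by the next, and the last by the first. Testing \eqref{cont} with a bump in $K$ gives
\begin{equation}\label{vol}
h_K^2\|f\|_{L^2(K)}\lesssim\|\sigma-\Pi_\cT\sigma\|_K+h_K^2\|f-f_K\|_{L^2(K)}.
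\end{equation}
This proves the first bound, and the second is trivial. For the third, \eqref{split} gives $\|(I-Q)(\sigma-\sigma_\cT)\|\le\|(I-\Pi_\cT)\rho\|\lesssim\eta_\cT$. Lemma~\ref{comp} gives $\|Q(\sigma-\sigma_\cT)\|=\dist(\sigma_\cT,X)\lesssim\eta_\cT$. Lastly, \eqref{angle} shows $\|e_\cT\|\lesssim\|\xi_\cT\|\lesssim E(\cT)$. So $\|\sigma-\sigma_\cT\|\lesssim E(\cT)$, and \eqref{ind} yields $\eta_\cT\lesssim E(\cT)$.
\end{proof}

\begin{lemma}[Quasi-orthogonality]\label{qo}
For every nested sequence $(\cT_j)$ in $\T$ and every $k$,
\[
\|(Q-Q_k)\rho\|^2+\sum_{j\ge k}\|\sigma_{j+1}-\sigma_j\|^2\lesssim E_k^2.
\]
If the sequence is produced by rule \textup{(D)}, then also $\sum_{j\ge k}E_j^2\lesssim E_k^2$.
\end{lemma}
\begin{proof}
The bound for the first term follows from \eqref{split} and Lemma~\ref{equiv}. Next,
\[
\sigma_{j+1}-\sigma_j=(\Pi_{j+1}-\Pi_j)\rho-(Q_{j+1}-Q_j)\rho.
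\]
Each term on the right forms an orthogonal sequence in $j$. The sum is thus at most $2\|(I-\Pi_k)\rho\|^2+2\|(Q-Q_k)\rho\|^2\lesssim E_k^2$.

For the last claim we use estimator reduction \cite{CKNS}. With $\sigma_j$ held fixed, refining $K$ multiplies its squared contribution by at most $2^{-1/d}$, because $\sigma_j$ has no jumps inside $K$. The triangle inequality then gives
\[
\eta_{j+1}\le q\eta_j+C\|\sigma_{j+1}-\sigma_j\|,\qquad q^2=1-(1-2^{-1/d})\theta<1.
\]
Young's convolution inequality and Lemma~\ref{equiv} finish the proof.
\end{proof}

\section{Concentration of the estimator}
Fix an orthonormal basis of $\mathbb S$ for the product $\cC\sigma:\tau$. It gives an orthonormal Haar basis $(\psi_\alpha)$ of $H$, through which we identify $H$ with $\ell^2$. A basis function in the range of $\Delta_K$, with $K$ of generation $n$, has \emph{level} $\lfloor n/d\rfloor$. The constants on the roots have level $-1$. Every $\Pi_\cT$ is a coordinate projection. Let $\Pi^\ell$ be the one for the uniform mesh of generation $d\ell$; it keeps exactly the levels below $\ell$.

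We call $(a_\lambda)\subset H$, with levels $\ell(\lambda)\ge0$, a \emph{family of atoms} if the following holds.
\begin{itemize}
\item An atom of level $\ell$ is the restriction to $\Om$ of a function on $\R^d$ with integral zero and Lipschitz constant $\lesssim2^{\ell(1+d/2)}$, supported in a ball of radius $\lesssim2^{-\ell}$.
\item Any ball of radius $2^{-\ell}$ meets boundedly many of the supporting balls of level $\ell$.
\end{itemize}
The tensors $b_\gamma$ form such a family, with $2^{-\ell(\gamma)}\approx h_F$.

\begin{lemma}\label{schur}
Let $A=(\ip{\psi_\alpha}{a_\lambda})$ for a family of atoms, and let $A_i$ be the part of $A$ with $\ell(\alpha)-\ell(\lambda)=i$. Then $\|A_i\|\lesssim2^{-|i|/2}$, and $A_i$ has $O(2^{d|i|})$ nonzero entries in each row and column.
\end{lemma}
\begin{proof}
For $i\ge0$, the vanishing mean of $\psi_\alpha$ bounds the entries by $C2^{-i(1+d/2)}$. There are $O(1)$ of them for each $\alpha$ and $O(2^{di})$ for each $\lambda$.

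For $i<0$, the entries are $O(2^{-d|i|/2})$. An entry vanishes unless the supporting ball of $a_\lambda$ meets the boundary of one of the simplices on which $\psi_\alpha$ is constant. So there are $O(2^{(d-1)|i|})$ of them for each $\alpha$ and $O(1)$ for each $\lambda$. Schur's test applies in both cases.
\end{proof}

In the spirit of \cite{CDD}, we call a family of matrices \emph{compressible} if it is uniformly bounded and has the following property. For each $\varepsilon>0$ there is $N$ such that every member lies within $\varepsilon$, in operator norm, of a bounded matrix with at most $N$ nonzero entries per column. Sums, products and uniform limits of compressible families are compressible.

A \emph{weight} is a positive function $\varpi$ on $\mathbb Z$ with $1/2\le\varpi(\ell+1)/\varpi(\ell)\le2$. We write $D$ for the operator that multiplies each coordinate by the weight of its level. By Lemma~\ref{schur}, $A$ and $A^*$ are compressible. Moreover, $D^sAD^{-s}$ and $D^sA^*D^{-s}$ are bounded uniformly in $\varpi$ for $|s|\le1/4$.

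Let $J$ be the matrix $A$ of the family $(b_\gamma)$, so that $J^*\tau=(\ip\tau{b_\gamma})_\gamma$. We need one more family. For $\ell\ge0$, take the tensor product cubic B-splines on the grid $2^{-\ell}\mathbb Z^d$ whose supports lie in $\Om$, and multiply them by $2^{\ell(d/2-2)}$. Call these functions $\varphi_\lambda\in W$. Their Hessians form a family of atoms, whose matrix we denote by $G$. The range of $G$ lies in $X$, and $G^*$ vanishes on $Y$. The next lemma is a standard multilevel decomposition, cf.\ \cite{Os}.

\begin{lemma}\label{frame}
For all $\tau\in H$ we have $\|(I-Q)\tau\|\lesssim\|G^*\tau\|$.
\end{lemma}
\begin{proof}
Write $(I-Q)\tau=\na^2w$ with $w\in W$, extended by zero. Let $s_\ell$ be the $L^2(\R^d)$ projection of $w$ onto all cubic splines of level $\ell$. Then $\|w-s_\ell\|_{L^2}^2\lesssim\int\min(1,2^{-\ell}|\xi|)^8|\hat w|^2\,d\xi$, and hence $\sum_\ell16^\ell\|w-s_\ell\|_{L^2}^2\lesssim\|\na^2w\|^2$.

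Obtain $v_\ell$ from $s_\ell$ by deleting the B-splines not supported in $\Om$. Local stability of the B-spline basis gives
\[
\|w-v_\ell\|_{L^2}\lesssim\|w-s_\ell\|_{L^2}+\|w\|_{L^2(\{\dist(\cdot,\partial\Om)\le C2^{-\ell}\})}.
\]
Hardy's inequality $\int_\Om w^2\dist(\cdot,\partial\Om)^{-4}\lesssim\|\na^2w\|^2$ \cite[Theorem 1.4.4.4]{Gr} now gives $\sum_\ell16^\ell\|w-v_\ell\|^2_{L^2}\lesssim\|\na^2w\|^2$.

The spans of the $\varphi_\lambda$ of successive levels are nested. Expanding $v_0$ and the differences $v_\ell-v_{\ell-1}$, we get $\na^2w=Gc$ with $\|c\|\lesssim\|\na^2w\|$. Finally, $\|\na^2w\|^2=\ip\tau{Gc}\le\|G^*\tau\|\,\|c\|$.
\end{proof}

The following lemma plays the role that fractional stability of the Ritz projection plays in \cite{DS}.

\begin{lemma}\label{inverse}
There is a compressible family of operators $R_\cT:\ell^2\to X_\cT$, $\cT\in\T$, with $R_\cT G^*e=e$ for all $e\in X_\cT$. For some $s\in(0,1/4]$, the operators $D^sR_\cT D^{-s}$ are bounded uniformly in $\cT$ and in the weight.
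\end{lemma}
\begin{proof}
The self-adjoint operator $S_\cT:=\Pi_\cT GG^*\Pi_\cT$ maps into $X_\cT$. By Lemma~\ref{frame} and \eqref{angle}, $\ip{S_\cT e}e\gtrsim\|e\|^2$ on $X_\cT$. With $\zeta:=\|G\|^{-2}$, the operators
\[
U_n:=\zeta(I-\zeta S_\cT)^n\Pi_\cT G
\]
therefore satisfy $\|U_n\|\lesssim q^n$, where $q<1$ is independent of $\cT$. Put $R_\cT:=\sum_{n\ge0}U_n$. The Neumann series gives $R_\cT G^*e=e$ on $X_\cT$. For each $n$, the family $U_n$ is compressible, and hence so is $R_\cT$.

Since $D$ commutes with $\Pi_\cT$, we have $\|D^{1/4}U_nD^{-1/4}\|\le C^{n+1}$. The three lines theorem gives $\|D^sU_nD^{-s}\|\lesssim(q^{1-4s}C^{4s})^n$. This is summable for small $s>0$.
\end{proof}

From now on $s$ denotes this exponent.

\begin{lemma}[Concentration]\label{conc}
For each $\varepsilon>0$ there is $N_\varepsilon$ with the following property. For all $\cT\in\T$ and all finite $\Lambda\subset\F$, there is $\cR\subset\cT$ with
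\[
\#\cR\le N_\varepsilon\#\Lambda\quad\text{and}\quad\eta_\cT(\cT\setminus\cR)\lesssim\varepsilon E(\cT)+E(\cA(\cT)\cup\Lambda).
\]
The hidden constant does not depend on $\varepsilon$.
\end{lemma}
\begin{proof}
Put $E':=E(\cA(\cT)\cup\Lambda)$. By \eqref{eT}, $G^*e_\cT=G^*\xi_\cT$. Therefore
\[
J^*(\sigma-\sigma_\cT)=J^*(I-\Pi_\cT)\sigma+J^*R_\cT G^*\xi_\cT,
\]
and the operators $J^*$ and $J^*R_\cT G^*$ are compressible.

Let $\tau$ be $(I-\Pi_\cT)\sigma$ or $\xi_\cT$. Then $\tau=\sum_{K\notin\cA(\cT)}\Delta_K\tau$ and $\|\Delta_K\tau\|^2\lesssim\delta_K$. The terms with $K\in\Lambda$ have $O(\#\Lambda)$ coordinates and total norm $\lesssim E(\cT)$. The other terms have total norm $\lesssim E'$. Hence $J^*(\sigma-\sigma_\cT)$ lies within distance $C(\varepsilon E(\cT)+E')$ of a vector with at most $C_\varepsilon\#\Lambda$ nonzero entries.

Let $\cR$ consist of $\cT\cap\Lambda$ and of the elements having a face that carries one of these entries. The volume terms of the remaining elements have square sum at most $E'^2$. The claim follows from \eqref{ind}.
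\end{proof}

\section{A maximal inequality for the indicators}
This section is needed only for rule (M). We start with a local regularity estimate for discrete biharmonic functions, valid up to the boundary.

\begin{lemma}\label{interior}
There is $C_0\ge2$ with the following property. Let $x\in\overline\Om$, $r>0$ and $e\in X_\cT$. Suppose that $\ip e{\na^2\varphi}=0$ for all $\varphi\in W$ supported in $B(x,C_0r)$. Then, for all $\ell\ge0$ with $2^{-\ell}\le r$,
\[
\|(I-\Pi^\ell)e\|_{B(x,r)}\lesssim(2^\ell r)^{-s}\|e\|_{B(x,C_0r)}.
\]
\end{lemma}
\begin{proof}
If $r>\diam\Om$, then $e=0$ by \eqref{angle}. Otherwise let $m\ge0$ be minimal with $2^{-m}\le r$, so that $2^{-m}\approx r$ and $\ell\ge m$. If all elements meeting $B(x,r)$ have generation at most $dm$, the left side is zero. So, by \eqref{lip}, we may assume that all elements within distance $O(r)$ of $x$ have size $O(r)$. Put $M:=\|e\|_{B(x,C_0r)}$, with $C_0$ large.

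Choose $C_1$ so that $B(x,C_1r)$ contains every element that meets a simplex of generation $dm$ meeting $B(x,r)$. Let $\chi$ be a smooth function, equal to one on that ball and supported in $B':=B(x,2C_1r)$, with $|\na^i\chi|\lesssim r^{-i}$. Lemma~\ref{comp} gives $w\in W$ with $\Pi_\cT\na^2w=e$, and the norm of $\na^2w$ within distance $O(r)$ of $x$ is $\lesssim M$. Let $v:=w$ if $B'\not\subset\Om$. Otherwise let $v$ be $w$ minus its best affine approximation on $B'$. In both cases $\chi v\in W$. The Friedrichs or Poincar\'e inequality gives $r^{i-2}\|\na^iv\|_{L^2(B')}\lesssim M$ for $i=0,1,2$.

Define $e':=\Pi_\cT\na^2(\chi v)\in X_\cT$. By the choice of $C_1$, we have $(I-\Pi^\ell)e'=(I-\Pi^\ell)e$ on $B(x,r)$. Use the weight $\varpi(j)=2^{\max(j-m,0)}$. It suffices to prove $\|D^se'\|\lesssim M$, and by Lemma~\ref{inverse} this follows from $\|D^sG^*e'\|\lesssim M$. We write $e'=\chi e+\Pi_\cT y_1+y_2$, where
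\[
y_1:=2\sym(\na\chi\otimes\na v)+v\na^2\chi,\qquad y_2:=\Pi_\cT(\chi\na^2w)-\chi\Pi_\cT\na^2w.
\]

We claim that $y=\Pi_\cT y_1$ and $y=y_2$ both satisfy
\begin{equation}\label{ybound}
\|y\|\lesssim M,\qquad\|(I-\Pi^j)y\|\lesssim2^{m-j}M\quad(j\ge m).
\end{equation}
For $\Pi_\cT y_1$ this follows from $\|y_1\|+r\|\na y_1\|_{L^2}\lesssim M$, because $\Pi_\cT$ and $\Pi^j$ commute. The tensor $y_2$ vanishes on the elements not meeting $B'$. On the other elements $K$,
\[
\|y_2\|_K\lesssim h_Kr^{-1}\|\na^2w\|_K\quad\text{and}\quad|\na y_2|\lesssim r^{-1}|e|.
\]
A simplex of generation $dj$ either is a union of elements or lies in one element. The first bound in the former case and the second bound in the latter give \eqref{ybound}. Since $s<1$, it follows that $\|D^sG^*y\|\lesssim\|D^sy\|\lesssim M$.

It remains to treat $\chi e$. The levels below $m$ have weight one and are handled by $\|G^*(\chi e)\|\lesssim M$. For $\ell(\lambda)=j\ge m$, the hypothesis applied to $\chi\varphi_\lambda$ gives
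\[
|\ip{\chi e}{\na^2\varphi_\lambda}|=|\ip e{\chi\na^2\varphi_\lambda-\na^2(\chi\varphi_\lambda)}|\lesssim2^{m-j}\|e\|_{B'\cap\operatorname{supp}\varphi_\lambda}.
\]
Bounded overlap on each level yields $\|D^sG^*(\chi e)\|\lesssim M$.
\end{proof}

The dyadic argument of \cite{Li} enters the next proof in \eqref{z3}. Its logarithm is absorbed by the decay from Lemma~\ref{interior}. Iterating an interior estimate to obtain low rank is an idea from \cite{BH}.

\begin{lemma}\label{gram}
Let $(\cT_j)$ be nested and let $\Gamma$ be a finite set of indices $\gamma$. For each $\gamma\in\Gamma$, let $j(\gamma)$ be such that the face of $\gamma$ is a face of $\cT_{j(\gamma)}$. Then $z_\gamma:=(I-Q_{j(\gamma)})b_\gamma$ satisfy
\[
\sum_{\gamma,\gamma'\in\Gamma}|\ip{z_\gamma}{z_{\gamma'}}|\lesssim\#\Gamma.
\]
\end{lemma}
\begin{proof}
If $j(\gamma)\le j(\gamma')$, then $\ip{z_\gamma}{z_{\gamma'}}=\ip{b_\gamma}{z_{\gamma'}}$. It therefore suffices to bound the sum of $|\ip{b_\gamma}{z_{\gamma'}}|$ over all pairs.

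\emph{Step 1: three estimates.} Let $\cT=\cT_{j(\gamma')}$, $b=b_{\gamma'}$ and $z=z_{\gamma'}$, and let $F'$ be the face of $\gamma'$. We have $z=(I-\Pi_\cT)b+e$, where
\[
e=(\Pi_\cT-Q_\cT)b=R_\cT G^*\Pi_\cT b\in X_\cT.
\]
With the weight $2^{|\ell-\ell(\gamma')|}$, Lemmas~\ref{schur} and~\ref{inverse} give $\|D^sJ^*z\|\lesssim1$. Thus, for every $\ell$,
\begin{equation}\label{z1}
\Big(\sum_{\ell(\gamma)=\ell}|\ip{b_\gamma}{z_{\gamma'}}|^2\Big)^{1/2}\lesssim2^{-s|\ell-\ell(\gamma')|}.
\end{equation}
Moreover, $z\in Y$, and $z=e$ outside $\omega_{F'}$. Lemma~\ref{interior} therefore gives, for $2^{-\ell}\le r$,
\begin{equation}\label{z2}
\|(I-\Pi^\ell)z\|_{B(x,r)}\lesssim(2^\ell r)^{-s}\|z\|_{B(x,C_0r)}\quad\text{if }B(x,C_0r)\cap\omega_{F'}=\emptyset.
\end{equation}
Finally, every $U'\subset\Gamma$ with $N'\ge1$ elements satisfies
\begin{equation}\label{z3}
\sum_{\gamma'\in U'}|\ip{z_{\gamma'}}\tau|^2\lesssim\log^2(2N')\,\|\tau\|^2\quad\text{for all }\tau\in H.
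\end{equation}
This is the Rademacher--Menshov argument. Number $U'$ by increasing $j(\gamma')$. Let $b^i$ and $Q^i$ be the corresponding tensors and projections, and put $Q^0=0$. Split $(0,i]$ into dyadic intervals $(a,a']$ of distinct lengths. Then $Q^i$ is the sum of the differences $Q^{a'}-Q^a$. For one length these differences are mutually orthogonal projections, and each $i$ uses at most one of them. Since $J$ is bounded, each length contributes $O(\|c\|)$ to the norm of $\sum_ic_iQ^ib^i$. There are $O(\log2N')$ lengths, and \eqref{z3} follows by duality.

\emph{Step 2: grouping the pairs.} Let $x_\gamma$ be the barycenter of the face of $\gamma$. Let $L_0\ge\diam\Om$ be a large constant, to be fixed in Step 4. For a pair $(\gamma,\gamma')$, let $m$ be the largest integer with
\[
0\le m\le\min(\ell(\gamma),\ell(\gamma')),\qquad|x_\gamma-x_{\gamma'}|\le L_02^{-m}.
\]
Put $g:=\ell(\gamma)-m$ and $g':=\ell(\gamma')-m$. We group the pairs by $m$, $g$, $g'$ and the half-open dyadic cube of side $2^{-m}$ that contains $x_\gamma$.

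For one group, let $U$ and $U'$ be the sets of first and second members, with cardinalities $N\lesssim2^{dg}$ and $N'\lesssim2^{dg'}$. For fixed $g,g'$, each index lies in boundedly many of the sets $U$ and $U'$. It is thus enough to prove, for some $\varepsilon_0>0$, that
\begin{equation}\label{block}
\Sigma:=\sum_{\gamma\in U,\,\gamma'\in U'}|\ip{b_\gamma}{z_{\gamma'}}|\lesssim2^{-\varepsilon_0(g+g')}(N+N').
\end{equation}
Put $a(\gamma'):=(\sum_{\gamma\in U}|\ip{b_\gamma}{z_{\gamma'}}|^2)^{1/2}$, so that $\Sigma\le N^{1/2}\sum_{\gamma'\in U'}a(\gamma')$.

\emph{Step 3: two easy cases.} Let $c:=s/(d+2s)$. If $g\le cg'$, then \eqref{z1} gives
\[
\Sigma\lesssim2^{dg/2-s(g'-g)}N'\le2^{-sg'/2}N'.
\]
If $g'=0$, then $N'\lesssim1$, and \eqref{z1} gives $\Sigma\lesssim2^{-sg}N$. Both bounds imply \eqref{block}.

\emph{Step 4: the case $1\le g'<g/c$.} Here $g\ge1$ as well, so the pairs of the group satisfy $|x_\gamma-x_{\gamma'}|>L_02^{-m-1}$. Let $V$ be the union of the simplices of generation $dm$ that meet the support of some $b_\gamma$ with $\gamma\in U$. Fix $x\in V$ and a constant $C_2\ge1$ with $V\subset B(x,C_22^{-m})$. Put
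\[
B_i:=B(x,C_0^iC_22^{-m}),\qquad n:=\lceil d^2/(cs^2)\rceil.
\]
The constants $C_0$, $C_2$ and $n$ do not depend on $L_0$. We fix $L_0$ so large that $B_{n+1}$ misses $\omega_{F'}$ for all $\gamma'\in U'$.

Let $z=z_{\gamma'}$ and $j:=m+\lfloor g/2\rfloor$. Split the restriction of $z$ to $V$ by means of $\Pi^j$. Lemma~\ref{schur} and \eqref{z2} give
\[
a(\gamma')\lesssim\|(I-\Pi^j)z\|_V+2^{-g/4}\|z\|_V\lesssim2^{-sg/2}\|z\|_{B_1}.
\]
Now let $p:=\lceil sg/(2d)\rceil$. By \eqref{z2}, for $1\le i\le n$,
\[
\|z\|_{B_i}\le\|\Pi^{m+p}z\|_{B_i}+C2^{-sp}\|z\|_{B_{i+1}}.
\]
Since $\|z\|\lesssim1$, iteration gives $\|z\|_{B_1}\lesssim\|\Pi^{m+p}z\|_{B_n}+2^{-spn}$.

Only $O(2^{dp})$ simplices of generation $d(m+p)$ meet $B_n$. We apply \eqref{z3} to an orthonormal basis of the tensors that are constant on these simplices and vanish elsewhere. This yields
\[
\sum_{\gamma'\in U'}\|z_{\gamma'}\|_{B_1}\lesssim N'^{1/2}2^{dp/2}\log(2N')+N'2^{-spn}\lesssim N'^{1/2}2^{sg/4}(1+g).
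\]
In the last step we used $N'\lesssim2^{dg/c}$ and $spn\ge dg/(2c)$. Hence $\Sigma\lesssim(NN')^{1/2}2^{-sg/4}(1+g)$. Since $g'<g/c$, this implies \eqref{block}.
\end{proof}

\begin{theorem}[Maximal inequality]\label{maximal}
Let $(\cT_j)$ be any nested sequence in $\T$, and let $k\ge0$ and $t>0$. The number of simplices that belong to some $\cT_j$ with $j\ge k$ and have indicator at least $t$ on that mesh is $\lesssim E_k^2/t^2$.
\end{theorem}
\begin{proof}
Put $y:=(Q-Q_k)\rho$. Then $\|y\|\lesssim E_k$ by Lemma~\ref{qo}, and $(Q-Q_j)\rho=(I-Q_j)y$ for $j\ge k$. By \eqref{ind}, \eqref{split} and Lemma~\ref{load}, the indicator of $K\in\cT_j$ satisfies
\[
\eta_K\lesssim\sum_{K'}\delta_{K'}^{1/2}+\sum_{\gamma:\,F\subset\partial K}|\ip y{(I-Q_j)b_\gamma}|.
\]
Here $K'$ runs through $K$ and its face neighbors in $\cT_j$. If $\eta_K\ge t$, then one of these boundedly many terms is $\gtrsim t$. Over all $j$, a given $K'$ or $\gamma$ occurs for only boundedly many $K\in\F$.

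Each $K'$ lies outside $\cA(\cT_k)$, so at most $O(E_k^2/t^2)$ of them have $\delta_{K'}\gtrsim t^2$. Next, let $\Gamma$ be a finite set of indices whose term is $\gtrsim t$ at some time $j(\gamma)\ge k$. With suitable signs, Lemma~\ref{gram} gives
\[
t\,\#\Gamma\lesssim\Big\langle y,\sum_{\gamma\in\Gamma}\pm z_\gamma\Big\rangle\lesssim E_k(\#\Gamma)^{1/2}.
\]
Thus $\#\Gamma\lesssim E_k^2/t^2$.
\end{proof}

\section{Instance optimality}
Let $(\cT_j)$ be produced by Algorithm~\ref{alg}, and write $\cA_j:=\cA(\cT_j)$. We first count the elements marked while the error stays within a factor two.

\begin{lemma}\label{phase}
There is $\kappa\in(0,1)$ with the following property. Let $k\ge0$, let $\Lambda\subset\F$ be finite, and let $\cJ$ be a set of indices $j\ge k$ such that
\[
E_j\ge E_k/2\quad\text{and}\quad E(\cA_j\cup\Lambda)\le\kappa E_j\quad\text{for all }j\in\cJ.
\]
Then $\sum_{j\in\cJ}\#\cM_j\lesssim\#\Lambda$.
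\end{lemma}
\begin{proof}
Put $\theta':=\theta$ for rule (D) and $\theta':=(1+\theta_*)/2$ for rule (M). Apply Lemmas~\ref{conc} and~\ref{equiv} with $\varepsilon$ and $\kappa$ small in terms of $1-\theta'$. For each $j\in\cJ$ we obtain $\cR_j\subset\cT_j$ with
\[
\#\cR_j\lesssim\#\Lambda,\qquad\eta_j^2(\cR_j)\ge\theta'\eta_j^2.
\]

Under rule (D), this gives $\#\cM_j\lesssim\#\Lambda$. By Lemma~\ref{qo}, $\#\cJ\lesssim1$.

Under rule (M), let $K\in\cM_j$. The elements $K'\in\cR_j$ with $\mu\eta_{K'}\le\eta_K$ carry at least $(\theta'-\theta_*)\eta_j^2$. Hence $\eta_K^2\,\#\Lambda\gtrsim\eta_j^2\gtrsim E_k^2$. No simplex is marked twice, so Theorem~\ref{maximal} gives the claim.
\end{proof}

\begin{theorem}[Instance optimality]\label{main}
Let $d\ge2$, and let Algorithm~\ref{alg} use rule \textup{(D)} or rule \textup{(M)}. There is a constant $C$, depending only on $\cT_0$, $\cC$ and the marking parameters, such that the following holds for all $f$ and $k$. If $\cT\in\T$ and $C(\#\cT-\#\cT_0)\le\#\cT_k-\#\cT_0$, then
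\begin{equation}\label{io}
\|\na^2u-\na_k^2u_k\|^2+\osc^2(f,\cT_k)\le C\big(\|\na^2u-\Pi_\cT\na^2u\|^2+\osc^2(f,\cT)\big).
\end{equation}
More generally, $E_k\le CE(\Lambda)$ for every $\Lambda\subset\F$ with $C\#\Lambda\le\#\cT_k-\#\cT_0$.
\end{theorem}
\begin{proof}
By Lemma~\ref{equiv}, the last claim with $\Lambda=\cA(\cT)$ implies \eqref{io} after enlarging $C$.

We first show that $E_j\to0$. Suppose instead that $E_j\downarrow E_\infty>0$. Choose $k$ with $E_k\le2E_\infty$ and a finite $\Lambda$ with $E(\Lambda)\le\kappa E_\infty$. Lemma~\ref{phase} gives $\sum_{j\ge k}\#\cM_j<\infty$. This is impossible, because every $\cM_j$ is nonempty.

We may therefore define $k_i:=\min\{j:E_j\le2^{-i}E_0\}$ for all $i\ge0$. Fix an integer $L$ with $2^{1-L}\le\kappa/2$. Let $\Lambda$ be finite with $E(\Lambda)\le\kappa E_k/2$, and put
\[
\cJ_i:=\{j<k:k_i\le j<k_{i+1}\},\qquad\Lambda_i:=\Lambda\cap(\cA_{k_{i+L}}\setminus\cA_{k_i}).
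\]
For $j\in\cJ_i$ we have $E_j>2^{-i-1}E_0\ge E_{k_i}/2$. A simplex outside $\cA_j\cup\Lambda_i$ lies outside $\Lambda$ or outside $\cA_{k_{i+L}}$. Consequently,
\[
E(\cA_j\cup\Lambda_i)^2\le E(\Lambda)^2+E_{k_{i+L}}^2\le(\kappa^2/4+4^{1-L})E_j^2\le\kappa^2E_j^2.
\]
So Lemma~\ref{phase} applies to $k_i$, $\Lambda_i$ and $\cJ_i$. The sets $\cA_j$ increase, and hence each simplex of $\Lambda$ belongs to at most $L$ of the sets $\Lambda_i$. With \eqref{closure} we obtain
\[
\#\cT_k-\#\cT_0\lesssim\sum_i\sum_{j\in\cJ_i}\#\cM_j\lesssim\sum_i\#\Lambda_i\le L\,\#\Lambda.
\]
Here $\Lambda\ne\emptyset$, since $E(\emptyset)=E_0\ge E_k$. For large $C$, the inequality $C\#\Lambda\le\#\cT_k-\#\cT_0$ thus forces $E(\Lambda)>\kappa E_k/2$.
\end{proof}

\begin{remark}
The right side of \eqref{io} contains the best approximation by discontinuous piecewise quadratics. Thus \eqref{io} implies \eqref{intro} and the optimal rates of \cite{HSX}, now without a restriction on $\theta$. It also transfers any non-algebraic decay of the best error, up to the two constants. If the bulk set is found by sorting, rule (M) shows that one constant $C$ serves for all $\theta\in(0,\theta_*]$.
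\end{remark}

\begin{remark}
The theorem is false for $\theta=1$. Let $K$ have generation $m$. Let $f_m$ be a polynomial on $K$, extended by zero, that has unit $L^2$ norm and is orthogonal to the affine functions. Take $f=f_m+2^{-2m/d}$. All indicators are positive, so the refinement is uniform and $E_k\gtrsim2^{-2k/d}$. On the other hand, $\|\sigma\|\lesssim2^{-2m/d}$. By \eqref{closure} and \eqref{ET}, the coarsest mesh $\cT$ containing $K$ has $\#\cT-\#\cT_0\lesssim m$ and $E(\cT)\lesssim2^{-2m/d}$. Now take $k=\lfloor m/2\rfloor$ and let $m\to\infty$.
\end{remark}

\section{Extensions}
\subsection{Arbitrary shape-regular competitors}
The competing mesh need not be related to $\cT_0$.

\begin{theorem}
Estimate \eqref{io} holds with $\cT$ replaced by any conforming simplicial mesh $\cS$ of $\Om$ with $C\#\cS\le\#\cT_k-\#\cT_0$. The constant $C$ then also depends on the shape regularity of $\cS$.
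\end{theorem}
\begin{proof}
Let $\Lambda$ be the set of $K\in\F$ that meet some $S\in\cS$ with $h_S<h_K$. By \eqref{lip} for $\cS$, the mesh size function satisfies $h_\cS\lesssim h_K$ on each $K\in\Lambda$. Thus
\[
\#\Lambda=\int_\Om\sum_{x\in K\in\Lambda}h_K^{-d}\,dx\lesssim\int_\Om h_\cS^{-d}\,dx=\#\cS.
\]
The set $\Lambda$ is closed under taking ancestors. It therefore defines a possibly nonconforming partition for which \eqref{ET} holds. An element $K$ of this partition satisfies $h_K\le h_S$ for all $S\in\cS$ that it meets, so it meets boundedly many of them. With $\tau:=\Pi_\cS\sigma$, and with $F$ running through the interior faces of $\cS$, it follows that
\[
E(\Lambda)^2\lesssim\|\sigma-\tau\|^2+\sum_Fh_F^d|[\tau]|^2+\|h_\cS^2f\|_{L^2(\Om)}^2.
\]
The tensors $b_\gamma$, built on $\cS$, give $h_F^{d/2}|[\tau]_t|\lesssim\|\sigma-\tau\|_{\omega_F}$. Testing \eqref{cont} with $\beta_F(x)(x-x_F)\cdot\nu$ gives
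\[
h_F^{d/2}|\nu\cdot[\cC\tau]\nu|\lesssim\|\sigma-\tau\|_{\omega_F}+h_F^2\|f\|_{L^2(\omega_F)}.
\]
Since $\cC$ is positive definite, $|[\tau]|\lesssim|[\tau]_t|+|\nu\cdot[\cC\tau]\nu|$. By \eqref{vol} on $\cS$, we conclude that $E(\Lambda)^2\lesssim\|\sigma-\tau\|^2+\osc^2(f,\cS)$. Now apply Theorem~\ref{main}.
\end{proof}

\subsection{The nonconforming linear element}
Theorem~\ref{main} also holds, with both marking rules and for all $d\ge2$, for the Crouzeix--Raviart discretization of the Poisson problem. Take $W=H_0^1(\Om)$ and $H=L^2(\Om;\R^d)$, use the face means as degrees of freedom, and replace $\na^2$ by $\na$ and $h_K^2\|f\|$ by $h_K\|f\|$. The proofs change only as follows.
\begin{itemize}
\item In Lemma~\ref{comp}, $Z_z$ consists of the piecewise affine functions without jumps, and the corrections are face bumps.
\item The test fields are $b_\gamma=h_F^{1-d/2}(\nu\,\partial_{\mathbf t}\beta_F-\mathbf t\,\partial_\nu\beta_F)$.
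\item In Lemmas~\ref{load} and~\ref{interior}, constants replace affine functions, and $y_1=v\na\chi$.
\item In Lemma~\ref{frame}, the B-splines are scaled by $2^{\ell(d/2-1)}$, the factor $16^\ell$ becomes $4^\ell$, and the first order Hardy inequality is used.
\end{itemize}

\subsection{Conforming elements with bulk marking}
The counting argument also upgrades the result of \cite{DS}. Consider the Poisson problem with Lagrange elements of fixed degree $p$. Let the meshes, the residual estimator and the total error $\err(\cT)^2=\frac12\|\na(u-u_\cT)\|^2_{L^2(\Om)}+\osc_\cT^2$ be as in \cite[Section 3]{DS}. For rule (D) with any $\theta\in(0,1)$, the following facts are known.
\begin{itemize}
\item[(i)] The total error is monotone under refinement, and $\err(\cT_{j+L})\lesssim q^L\err(\cT_j)$ for some $q<1$ \cite{CKNS,DS}.
\item[(ii)] There is $\kappa>0$ such that $\#\cM_j\lesssim\#\cT_*-\#\cT_j$ for every refinement $\cT_*$ of $\cT_j$ with $\err(\cT_*)\le\kappa\err(\cT_j)$. This is the extended comparison lemma of \cite{DS}.
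\item[(iii)] $\err(\cT)^2$ is equivalent to $\osc_\cT^2+\sum_{K\in\cT}\min_{v\in P_p}\|\na(u-v)\|_{L^2(K)}^2$ \cite{Ve}.
\end{itemize}

\begin{theorem}
This conforming method satisfies \eqref{intro} for every $\theta\in(0,1)$ and every $d\ge2$.
\end{theorem}
\begin{proof}
The sets $\cA(\cT)$ are closed under unions, by the overlay construction. They are closed under intersections, by the minimality of the conforming closure. Let $\cT\wedge\cT'$ be the mesh that corresponds to the intersection. Each of its elements belongs to $\cT$ or to $\cT'$, so (iii) gives $\err(\cT\wedge\cT')\lesssim\err(\cT)+\err(\cT')$.

Suppose that $\err(\cT)<c\err(\cT_k)$. For $j<k$, let $\cT_*$ be the overlay of $\cT_j$ and $\cT\wedge\cT_{j+L}$. By (i), $\err(\cT_*)\lesssim(c+q^L)\err(\cT_j)$. For small $c$ and large $L$, (ii) gives
\[
\#\cM_j\lesssim\#\big(\cA(\cT)\cap(\cA_{j+L}\setminus\cA_j)\big).
\]
Summing over $j<k$ and using \eqref{closure}, we get $\#\cT_k-\#\cT_0\lesssim L(\#\cT-\#\cT_0)$. Since $\cT\ne\cT_0$ for $c<1$, this proves \eqref{intro} for large $C$.
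\end{proof}

\section{Conclusion and comments}
The adaptive Morley element method is instance optimal for the total error in every dimension, with either classical marking rule and with minimal refinement. The statement concerns the number of elements, not the cumulative cost of the solves. The proof relies on the commuting property \eqref{commute}, and nonconforming elements without this property are not covered. For conforming elements we have treated only bulk marking. Maximum marking would require a conforming analogue of Theorem~\ref{maximal}, which we have not proved here.

\end{document}
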